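# Macroscopic spin domains and orthogonal low-energy states in short range spin glasses

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the Edwards–Anderson Ising spin glass with Gaussian couplings on a periodic lattice of side $L$ in $D\ge 2$ dimensions. For any fixed $k$, we prove that a typical sample has $k$ nearly orthogonal states within an energy $O(L^{(D-1)/2}\sqrt{\ln L})$ of the ground state. They are the leaves of a tree in which each step reverses a macroscopic contiguous spin domain. This establishes the Fisher–Huse bound $\theta\le (D-1)/2$ for system-size excitations. For at least a power-law fraction of samples, the whole tree lies within an energy of order one. At every positive temperature, the averaged overlap distribution gives at least power-law weight to every neighborhood of $q=0$. The proofs rest on a topological consequence of gauge invariance and assume nothing about the low temperature phase.

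## I. Introduction

The hierarchical organization of states in mean field spin glasses is now a theorem [1]. In three dimensions, even the existence of cheap large-scale excitations rests mostly on simulations and scaling arguments.

We consider the Edwards–Anderson model

$$H_J(S)=\sum_{e=\langle xy\rangle}J_eS_xS_y ,\qquad S_x=\pm1,$$

on the periodic hypercubic lattice with $N=L^D$ sites. The $J_e$ are independent standard Gaussians. A *state* is a spin configuration, and the overlap of two states is $q=N^{-1}\sum_xS_xS'_x$. We write $\langle\cdot\rangle$ for the Gibbs average over independent replicas at $T=1/\beta$, and $[\cdot]_J$ for the disorder average. The averaged overlap distribution is $P(q)$.

### A. Scenarios and earlier results

In the droplet picture, reversing a finite fraction of the spins costs $L^\theta$, and $P(0)\sim L^{-\theta}$. Fisher and Huse argued that $\theta\le(D-1)/2$ [2]. In the replica symmetry breaking (RSB) and "trivial-non-trivial" (TNT) [3] scenarios, both the cost and $P(0)$ are of order one.

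Domany, Hed, Palassini and Young [4] found numerically that the low temperature states form a hierarchy, whose splittings are induced by macroscopic contiguous domains. They called this picture SHICS. They also found a non-trivial $P(q)$ and evidence against ultrametricity. Their sizes, $L\le12$, left open whether domains beyond the second level remain macroscopic. Simulations up to $L=18$ have since favored RSB [5].

Rigorous results are much weaker. The RSB structure of local overlaps has been proved in the limit $D\to\infty$ (see Ref. [6] and references there), but this does not control the global overlap at fixed $D$.

The closest work is by Chatterjee [7]. Let $\Delta(A)$ be the cost of reversing a set $A$ in the ground state, and $\partial A$ its wall of bonds. He found a set with $N/4\le|A|\le3N/4$ and

$$\Delta(A)/|\partial A|=O(L^{-1/2}\sqrt{\ln L}).\tag{1}$$

Since $|\partial A|$ may be of order $N$, this does not improve on the cost $L^{D-1}$ of reversing half the sample. To our knowledge, no smaller power of $L$ has been proved for $D\ge3$, and no power-law lower bound on the weight of $P(q)$ near zero.

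The energy difference between periodic and antiperiodic boundary conditions is known to be $O(L^{(D-1)/2})$ [8]. That estimate compares two Hamiltonians, and does not produce an excitation of either.

### B. Trees of states induced by spin domains

A *domain* is a set of sites $\mathcal G$ such that both $\mathcal G$ and its complement are connected. Given integers $k,r$ and a number $\varepsilon>0$, a *domain tree* consists of a root state and $k$ branches with these properties:

- Each branch starts at the root and has at most $r$ steps.
- Each step reverses one domain. The domain and its complement each contain at least $\varepsilon N/(8r)$ sites.
- The final states of the branches, called leaves, satisfy $|q|\le\varepsilon$ pairwise.

The *cost* of the tree is the largest energy of any of its states, measured from the ground state.

Fix $D\ge2$, $k\ge2$ and $0<\varepsilon<1$. There are constants $r,C,L_0$, depending only on these, for which the following hold when $L\ge L_0$.

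**Theorem 1.**

(a) With probability at least $1-L^{-2}$, there is a domain tree of cost at most $CL^{(D-1)/2}\sqrt{\ln L}$.

(b) For every $0<t\le1$, there is a domain tree of cost at most $t$ with probability at least $(t/L)^C$.

**Theorem 2.** Let $0<T<\infty$, and let $W_k$ be the Gibbs probability that $k$ replicas satisfy $|q|\le\varepsilon$ pairwise.

(a) With probability at least $1-L^{-2}$,
$$W_k\ge\tfrac12\exp\big(-C\beta L^{(D-1)/2}\sqrt{\ln L}\big).$$

(b) With probability at least $((1+\beta)L)^{-C}$, one has $\langle q^2\rangle\le\varepsilon^2/2$. In particular,
$$\int_{|q|\le\varepsilon}P(q)\,dq\ge\tfrac12\big((1+\beta)L\big)^{-C}.$$

We do not estimate $C$. For a wider overlap window we obtain an explicit exponent.

**Theorem 3.** There is $c=c(D)>0$ such that, for all even $L\ge4$ and all $0<T<\infty$,
$$\int_{|q|\le3/4}P(q)\,dq\ge c\,(1+\beta)^{-2}L^{-(D-1/2)}.$$

In Sec. II we embed a sample in a family of samples that differ from it only near a few planes. In Sec. III we show that some member of the family must be highly degenerate. Section IV identifies the states and domains, Sec. V treats the overlap, and Sec. VI summarizes.

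## II. A family of bond realizations

### A. Construction

Fix integers $m,n\ge1$. In this section constants may depend on $D,m,n$. Number the sites $1,\dots,N$ layer by layer.

For a point $b=(b^0,\dots,b^m)$ of the unit sphere $\mathbb S^m$, divide $[0,N]$ into consecutive intervals of lengths $N(b^l)^2$. Let $g_x(b)$ be the integral over $[x-1,x]$ of the function that equals $\operatorname{sgn}b^l$ on the $l$th interval. This parametrization of signed partitions is that of Hobby and Rice [9].

The function $g_x$ is odd, and $|g_x|=1$ unless one of the $m$ division points lies in $(x-1,x)$. It is Lipschitz with constant $O(N)$, since the division points move at that speed and an interval changes sign only when its length vanishes.

For a bond $e=\langle xy\rangle$ and a second point $a\in\mathbb S^m$, put

$$t_e(b)=g_x(b)g_y(b),\qquad w_e(a,b)=(t_e^+,\;t_e^-a)\in\mathbb R\oplus\mathbb R^{m+1},$$

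where $t^\pm=\max(\pm t,0)$. Thus $|w_e|=|t_e|\le1$.

Let $\Omega=(\mathbb S^m)^{2n}$, with points $z=(a_1,b_1,\dots,a_n,b_n)$. Give each bond an independent standard Gaussian tensor $X_e\in(\mathbb R^{m+2})^{\otimes n}$, and define

$$J_e(z)=X_e\cdot\big(w_e(a_1,b_1)\otimes\cdots\otimes w_e(a_n,b_n)\big).\tag{2}$$

The original sample is $J_e=X_e\cdot(1,0)^{\otimes n}$. The family has three properties.

**1. Symmetry.** Replacing $b_i$ by $-b_i$ leaves $J(z)$ unchanged. Replacing $a_i$ by $-a_i$ multiplies $J_e(z)$ by $\operatorname{sgn}g_x(b_i)\operatorname{sgn}g_y(b_i)$, which is a gauge transformation. If $g_x(b_i)=0$, all couplings at $x$ vanish and the sign chosen at $x$ is immaterial.

**2. Distribution.** Call $e$ *regular* at $z$ if $s_e=\prod_i|t_e(b_i)|$ equals 1. At most $r_0=2Dmn$ bonds are irregular. For fixed $z$, write $J_e(z)=s_e\xi_e$, taking $\xi_e=J_e$ if $s_e=0$. The $\xi_e$ are independent standard Gaussians, and $|\xi_e|\le|X_e|$.

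**3. Locality.** Let $R(z)$ be the set of bonds with $t_e(b_i)\ne1$ for some $i$. Outside $R(z)$ we have $J_e(z)=\xi_e=J_e$. A bond $\langle xy\rangle\in R(z)$ with $x<y$ must have a division point in $(x-1,y)$. It therefore touches the layer of that point, or joins the last layer to the first. Hence

$$|R(z)|\le(D+2)mnL^{D-1}.\tag{3}$$

### B. Returning to the original sample

**Lemma 1.** Let $f$ satisfy $|f(J)-f(J')|\le\Lambda\sum_e|J_e-J'_e|$. Suppose that, almost surely, $\min_z f(J(z))\le f_0$ for a constant $f_0$. Then for $L\ge L_0(D,m,n)$:

(a) $f(J)\le f_0+C\Lambda L^{(D-1)/2}\sqrt{\ln L}$ with probability at least $1-L^{-2}$;

(b) for $0<t\le1$, $f(J)\le f_0+\Lambda t$ with probability at least $(t/L)^C$.

*Proof.* Let $\mathcal A$ be the event that $|X_e|\le N$ for all $e$. Its complement has probability $O(Ne^{-N^2/4})$. On $\mathcal A$,

$$\sum_e|J_e(z)-J_e(z')|\le C_1N^3|z-z'|.\tag{4}$$

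Also, $\Omega$ has a $\delta$-net of $O(\delta^{-2mn})$ points for each $\delta\le1$.

(a) Fix $z$ and condition on the tensors outside $R(z)$. On $R(z)$, both $J$ and $\xi$ are then standard Gaussian vectors, so $f(J)$ and $f(\xi)$ have the same conditional mean. As a function of these couplings, $f$ has Euclidean Lipschitz constant $\Lambda|R(z)|^{1/2}$. Gaussian concentration [10] gives

$$\Pr\big(|f(J)-f(\xi)|>2\Lambda u|R(z)|^{1/2}\big)\le4e^{-u^2/2}.$$

Since $\xi$ and $J(z)$ differ only on irregular bonds,

$$\Pr\big(|f(\xi)-f(J(z))|>\Lambda r_0u\big)\le2r_0e^{-u^2/2}.$$

Take $u$ to be a large multiple of $\sqrt{\ln L}$, and sum these bounds over an $N^{-3}$-net. By (4), on $\mathcal A$ some net point has $f(J(z))\le f_0+C_1\Lambda$. With (3), this proves (a).

(b) Take a net of mesh $t/(2C_1N^3)$, with $M$ points. Since $\Pr(\mathcal A)\ge1/2$, there is a deterministic net point $z$ such that

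$$\Pr\big(\mathcal A,\ f(J(z))\le f_0+\Lambda t/2\big)\ge\frac1{2M}.$$

Let $\eta=t/(2r_0N)$ and $J'_e=\max(s_e,\eta)\xi_e$. On $\mathcal A$ we have $\sum_e|J'_e-J_e(z)|\le t/2$. The density of $J'$ is at most $\eta^{-r_0}$ times the standard Gaussian density. The probability in (b) is therefore at least $\eta^{r_0}/(2M)\ge(t/L)^C$. ∎

The comparison of equally distributed samples in part (a) is the mechanism behind the boundary condition bound [8]. What remains is to find a degenerate sample to compare with.

## III. Topological methodology

As in the principal component analysis of Ref. [4], consider the correlation matrix $c_{xy}=\langle S_xS_y\rangle$. Its eigenvalues $\lambda_1\ge\lambda_2\ge\dots\ge0$ sum to $N$, so

$$\langle q^2\rangle=N^{-2}\sum_j\lambda_j^2\le\lambda_1/N.\tag{5}$$

**Proposition 2.** For every integer $K\ge2$ there are $m,n$, depending only on $K$, with the following property. For all $N\ge K$, all finite $\beta$ and all tensors $X$, some $z\in\Omega$ has $\lambda_1(J(z))\le N/K$.

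The idea is easiest to see for $m=n=1$. If $\lambda_1$ were always simple, we could follow its eigenvector from $a$ to $-a$. It would return as its own gauge transform, times a sign that depends continuously on $b$. Under $b\to-b$ the couplings are unchanged, while the gauge transformation is reversed. So the sign would have to change, which is impossible.

Sign changes of eigenvectors were used to detect degeneracy by Longuet-Higgins [11]. Hirano, Katsura and Hatsugai [12] combined them with gauge twists to force gap closing in quantum magnets. To handle eigenspaces of any bounded dimension, we replace the sign by a cohomology class.

### A. Tools

All cohomology has coefficients in $\mathbb F_2$, and $BG$ is the classifying space of $G$. We use these standard facts.

**(T1)** For a compact Lie group $G$, not necessarily connected, $H^*(BG)$ is a finitely generated algebra [13].

**(T2)** A central extension of $G$ by $\{\pm1\}$ has a class in $H^2(BG)$, natural under pullback. If $G$ is a finite product of copies of $\mathbb Z_2$, then $H^*(BG)$ is the polynomial ring on its coordinates. The class is then the quadratic form $Q$ for which a lift of $g$ has square $(-1)^{Q(g)}$ [14].

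**(T3)** If finitely many open sets cover a space, and a class $p_j$ vanishes on the $j$th set, then $\prod_jp_j=0$. This follows by taking the product in relative cohomology.

We also use the Steenrod squares $\mathrm{Sq}^l$. They commute with pullback. Their sum $\mathrm{Sq}$ is a ring homomorphism, and $\mathrm{Sq}\,u=u+u^2$ for $u$ of degree one.

### B. Proof of Proposition 2

Let $V=\mathbb Z_2^{2n}$ act on $\Omega$ by changing the signs of the $a_i$ and $b_i$. The action is free, and $\Omega/V=(\mathbb{RP}^m)^{2n}$. We have

$$H^*(BV)=\mathbb F_2[u_1,v_1,\dots,u_n,v_n],$$

and $H^*(\Omega/V)$ is its quotient by the relations $u_i^{m+1}=v_i^{m+1}=0$. The values of $n$ and $m$ will be chosen in steps 4 and 5.

**1. An open cover.** Suppose that $\lambda_1>N/K$ everywhere. At each point, between 1 and $K-1$ eigenvalues exceed $N/K\ge1$. So $\Omega$ is covered by the open, $V$-invariant sets

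$$U_j=\{z:\lambda_j>\max(\lambda_{j+1},1)\},\qquad1\le j<K.$$

Over $U_j$, the first $j$ eigenvectors span a continuous vector bundle $F$ of rank $j$.

**2. The symmetries anticommute on $F$.** If $g_x(b_i)=0$, the spin at $x$ is free, and the coordinate vector at $x$ is an eigenvector with eigenvalue 1. Every $\psi\in F(z)$ therefore has $\psi_x=0$.

Let $A_i$ send $a_i$ to $-a_i$ and $\psi_x$ to $\operatorname{sgn}(g_x(b_i))\psi_x$. By property 1 of Sec. II, it maps fibers isometrically onto fibers. It is continuous, because $\psi_x$ vanishes wherever the sign is discontinuous. Let $B_i$ send $b_i$ to $-b_i$ and leave $\psi$ unchanged. Since $g_x$ is odd,

$$A_i^2=B_i^2=1,\qquad A_iB_i=-B_iA_i,$$

and maps with different indices commute.

These relations define a central extension $\widetilde V$ of $V$. It acts on $F$, with its central element acting as $-1$. By (T2), its class is

$$\phi_0=\sum_{i=1}^nu_iv_i.$$

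**3. On $U_j/V$, this class comes from $BPO(j)$.** Here $PO(j)=O(j)/\{\pm1\}$. Let $\omega_0\in H^2(BPO(j))$ be the class of the extension $O(j)\to PO(j)$. The group

$$\Gamma=(\widetilde V\times O(j))/\{\pm(1,1)\}$$

acts freely on the orthonormal frames of $F$, with quotient $U_j/V$. We obtain a classifying map $U_j/V\to B\Gamma$. Its composite with $B\Gamma\to BV$ classifies the covering $U_j\to U_j/V$.

The group $\Gamma$ projects onto both $V$ and $PO(j)$. The extensions $\widetilde V\to V$ and $O(j)\to PO(j)$ pull back to the same extension, namely $\widetilde V\times O(j)\to\Gamma$. Hence there is a map $\pi_j:U_j/V\to BPO(j)$ with $\pi_j^*\omega_0=\phi_0|_{U_j/V}$.

Define $\phi_{l+1}=\mathrm{Sq}^{2^l}\phi_l$ and $\omega_{l+1}=\mathrm{Sq}^{2^l}\omega_l$. By naturality,

$$\pi_j^*\omega_l=\phi_l|_{U_j/V}\qquad\text{for all }l\ge0.\tag{6}$$

**4. A polynomial that vanishes on $U_j/V$.** The classes $\phi_l$ appear in Quillen's work on extraspecial groups [14]. By induction,

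$$\phi_l=\sum_i\big(u_i^{2^l}v_i+u_iv_i^{2^l}\big)\qquad(l\ge1).$$

Thus $\partial\phi_l/\partial u_i=v_i^{2^l}$ for all $l\ge0$. For $0\le l<n$, the determinant of this matrix is nonzero, since it contains $\prod_iv_i^{2^{i-1}}$ exactly once.

It follows that $\phi_0,\dots,\phi_{n-1}$ are algebraically independent in $H^*(BV)$. Indeed, by the chain rule, a nonzero relation of least degree would have all partial derivatives zero. Over $\mathbb F_2$ it would then be the square of a relation of lower degree.

Using (T1), choose $n$ larger than the number of generators of $H^*(BPO(j))$ for every $j<K$. Then $\omega_0,\dots,\omega_{n-1}$ satisfy a nonzero polynomial relation $Q_j$, which depends only on $j$ and $n$. The polynomial $Q_j(\phi_0,\dots,\phi_{n-1})$ is nonzero, but by (6) it vanishes on $U_j/V$. Let $p_j$ be one of its nonzero homogeneous components.

**5. Contradiction.** The polynomials $p_j$ do not depend on $m$, $N$, $\beta$ or $X$. Choose $m>\sum_j\deg p_j$. Then $\prod_jp_j$ is nonzero in $H^*(\Omega/V)$. This contradicts (T3). ∎

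## IV. State space structure and correlated domains

From now on take $K=\lceil4k^2/\varepsilon^2\rceil$, with $m,n$ as in Proposition 2. If a measure on states has mean squared overlap at most $1/K$, Markov's inequality shows that $k$ independent draws satisfy

$$\Pr\big(\text{all pairs have }|q|\le\varepsilon/2\big)\ge1-\binom k2\frac4{K\varepsilon^2}\ge\frac12.\tag{7}$$

### A. Orthogonal ground states

For each $\beta$, Proposition 2 and (5) give a point $z_\beta$ with $\langle q^2\rangle\le1/K$. Let $\beta\to\infty$ along a sequence for which $z_\beta\to z_*$ and the Gibbs measures converge.

A state that is not a ground state of $J(z_*)$ has excitation energy bounded away from zero near $z_*$, so its weight tends to zero. Applying (7) to the limiting measure, we find ground states $S^1,\dots,S^k$ of $J(z_*)$ with $|q|\le\varepsilon/2$ pairwise.

### B. Identifying the spin domains

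Take any ground state $S^0$ of $J(z_*)$ as the root. The bonds on which $S^\mu_xS^\mu_y\ne S^0_xS^0_y$ form a cut. In a connected graph, every cut is a disjoint union of minimal cuts, and both sides of a minimal cut are connected. So, up to a global sign, $S^\mu$ is obtained from $S^0$ by reversing domains $\mathcal G_1,\dots,\mathcal G_s$ with disjoint walls.

The energies of these reversals add. Each is nonnegative and their sum is zero. Therefore reversing any subcollection of them gives a ground state.

**Lemma 3.** Almost surely, for every $z$ and every pair of ground states of $J(z)$, such a decomposition has $s\le r:=r_0+2mn$.

*Proof.* Otherwise $p=2mn+1$ of the walls contain only regular bonds. Choose one bond $e_l$ from each. Let $\tau\in\{\pm1\}^p$ list the products $S^0_xS^0_y$ on these bonds, and let $\tau^l$ be $\tau$ with its $l$th entry reversed.

Let $E_\tau(z)$ be the minimum energy of all the *other* bonds, over states with pattern $\tau$. Since ground states realize both $\tau$ and $\tau^l$,

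$$Y_l(z):=2\tau_lJ_{e_l}(z)+E_\tau(z)-E_{\tau^l}(z)=0,\qquad l=1,\dots,p.$$

Now fix the bonds and the pattern, for which there are finitely many choices. Let $Z\subset\Omega$ be the set where all the $e_l$ are regular. For fixed $z\in Z$, conditioning on the other bonds shows that $Y(z)$ has density at most 1 in $\mathbb R^p$.

On the event $\max_e|X_e|\le\rho$, the map $Y$ is Lipschitz with a deterministic constant. A zero in $Z$ then forces $|Y|=O(\delta)$ at some point of a $\delta$-net of $Z$. This has probability $O(\delta^{-2mn}\delta^p)=O(\delta)$. Let $\delta\to0$, and then $\rho\to\infty$. ∎

**Proof of Theorem 1.** From each branch, discard the domains for which $\min(|\mathcal G|,N-|\mathcal G|)<\varepsilon N/(8r)$. Up to a global sign, each leaf changes on at most $\varepsilon N/8$ sites. Each $|q|$ therefore changes by at most $\varepsilon/2$. The result is a domain tree of cost zero for $J(z_*)$.

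The set of all domain trees does not depend on the couplings. Let $f(J)$ be the least cost of such a tree. Then $f$ satisfies Lemma 1 with $\Lambda=2$ and $f_0=0$, and the two parts of the lemma give the two parts of the theorem. ∎

### C. Excitations of the ground state

The overlap matrix of the leaves has norm at most $1+(k-1)\varepsilon$. Their squared overlaps with the ground state sum to at most this number, so one leaf has $q^2\le1/k+\varepsilon$ with the ground state.

Consequently, a fraction of the ground state spins as close to one half as we please can be reversed at the cost given in Theorem 1(a). This is the bound $\theta\le(D-1)/2$. As in Ref. [7], this particular set $A$ need not be connected.

For $k=8$ and $\varepsilon=1/8$ we have $N/4\le|A|\le3N/4$, and the isoperimetric inequality gives $|\partial A|\ge cL^{D-1}$. Hence, with probability at least $1-L^{-2}$,

$$\frac{\Delta(A)}{|\partial A|}\le CL^{-(D-1)/2}\sqrt{\ln L},\qquad\frac{\Delta(A)}{|\partial A|^{1/2}}\le C\sqrt{\ln L}.$$

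The first bound improves the exponent in (1) for every $D\ge3$. Reference [7] asks whether the second ratio can be made small. We reach the square-root scale up to the logarithm, but do not show that the ratio tends to zero.

### D. Spin blocks and the state hierarchy

The leaves can also be arranged in a binary dendrogram of any prescribed depth $h$, with macroscopic splittings throughout. Take $k=4^{h+1}$ and $\varepsilon=1/4$.

Put two sites in the same *block* if their relative orientation is the same in all leaves. Blocks are rigid, though not necessarily connected. There are at most $2^{k-1}$ of them. Call a block large if it has at least $2^{-k-1}N$ sites, so that the large blocks cover at least $3N/4$ sites.

Let $\mathcal C$ be any set of at least 16 leaves, and let $\bar c_{xy}$ be the average of $S_xS_y$ over $\mathcal C$. Then

$$N^{-2}\sum_{x,y}\bar c_{xy}^{\,2}\le\frac1{|\mathcal C|}+\varepsilon^2\le\frac18<\Big(\frac34\Big)^2\cdot\frac14 .$$

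So $|\bar c_{xy}|\le1/2$ for some $x,y$ in two large blocks. The relative orientation of these blocks splits $\mathcal C$ into two parts, each containing at least a quarter of its states. Starting from all $k$ leaves, we can repeat this through $h$ complete levels.

## V. State overlap

### A. Overlaps near zero

**Proof of Theorem 2.** (a) Let $f=-T\ln W_k$. Its derivative in $J_e$ is the difference of two averages of $\sum_{\mu=1}^kS^\mu_xS^\mu_y$, so it is bounded by $2k$. By (7), $f(J(z_\beta))\le T\ln2$. Apply Lemma 1(a).

(b) Let $f=\langle q^2\rangle=N^{-2}\sum c_{xy}^2$. Since $|\partial c_{xy}/\partial J_e|\le\beta$, we may take $\Lambda=2\beta$. Also $f(J(z_\beta))\le1/K\le\varepsilon^2/16$. Lemma 1(b), with $t=\varepsilon^2/(8+8\beta)$, gives $\langle q^2\rangle\le\varepsilon^2/2$ with the stated probability. In such a sample, at least half of the overlap distribution lies in $|q|\le\varepsilon$. ∎

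### B. An explicit exponent

**Proof of Theorem 3.** Let $R$ be the wall of a slab of thickness $L/2$, so that $|R|=2L^{D-1}$. Let $\Theta$ be the diagonal matrix equal to $-1$ on the slab and $+1$ elsewhere.

Take a pair $Y=(J,\tilde J)$ of independent samples. For $0\le\varphi\le\pi$, replace $J_e$ on $R$ by $J_e\cos\varphi+\tilde J_e\sin\varphi$. The endpoints of this path are related by the gauge transformation $\Theta$. If $\lambda_1>\lambda_2$ along the path, a continuous unit top eigenvector satisfies

$$\psi(\pi)=\chi(Y)\,\Theta\psi(0),\qquad\chi(Y)=\pm1.$$

Translation by $L/2$ across the slab preserves $R$ and the law of $Y$, but sends $\Theta$ to $-\Theta$. The two values of $\chi$ are therefore equally likely.

Let $Y'$ be an independent copy of $Y$. Apply the same construction to $Y\cos s+Y'\sin s$ for $0\le s\le\pi/2$, obtaining a rectangle of samples $J(\varphi,s)$. If $\lambda_1>\lambda_2$ on the whole rectangle, then $\chi(Y)$ and $\chi(Y')$ are both defined, and they are equal by continuity. This has probability at most $1/2$.

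So with probability at least $1/2$, some point has $\lambda_1=\lambda_2\le N/2$. There $\langle q^2\rangle\le1/2$ by (5), and the Gibbs probability $W$ of $|q|\le3/4$ is at least $1/9$. Hence

$$\Big[\max_{\varphi,s}W\Big]_J\ge\frac1{18}.\tag{8}$$

We now bound this maximum by the mean. Since $|\partial W/\partial J_e|\le4\beta W$, the smooth function $f=W^{1/3}$ obeys $|\partial f/\partial J_e|\le\frac43\beta f$.

At each point, $J(\varphi,s)$ is a standard Gaussian sample. Its derivatives in $\varphi$ and $s$ are standard Gaussian vectors on $R$ and on all bonds, respectively, and each is independent of $J(\varphi,s)$. Therefore

$$[\,|\partial_\varphi f|^3]_J\le CM_1^3[W]_J,\qquad[\,|\partial_sf|^3]_J\le CM_2^3[W]_J,$$

where $M_1=\lceil\beta|R|^{1/2}\rceil$ and $M_2=\lceil\beta(DN)^{1/2}\rceil$.

Divide the rectangle into $M_1\times M_2$ equal cells, and rescale each to the unit square. On that square, the Sobolev–Morrey inequality reads

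$$\max f^3\le C\int\big(f^3+|\partial_1f|^3+|\partial_2f|^3\big).$$

Summing over cells and averaging gives

$$[\max W]_J\le CM_1M_2[W]_J\le C(1+\beta)^2L^{D-1/2}[W]_J.$$

Comparison with (8) completes the proof. ∎

## VI. Summary and discussion

We have shown that the Edwards–Anderson model has arbitrarily many nearly orthogonal low-energy states, linked by reversals of macroscopic contiguous domains. In three dimensions their cost in a typical sample is $O(L\sqrt{\ln L})$, compared with $L^2$ for a macroscopic domain in a ferromagnet. At fixed temperature and even $L$, the weight of $P(q)$ on $|q|\le3/4$ is at least of order $L^{-5/2}$.

Within this energy window, the macroscopic domains seen in Ref. [4] exist at all large sizes, and the number of macroscopic levels is unbounded. Our trees consist of individual states, and we make no claim about the barriers between them.

The stronger claims of that work remain open. We do not prove that the cost is of order one in a *typical* sample, or that $P(0)$ stays positive as $L\to\infty$. Nor do we decide ultrametricity. Our bounds are compatible with the droplet, TNT and RSB scenarios, and any description of the low temperature phase must obey them.
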